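\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\con}{\operatorname{con}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sN}{\mathcal{N}}
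\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fz}{\mathfrak{z}}

\title[Superrigidity on homogeneous spaces]{Superrigidity of lattice actions\\ on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a semi-simple Lie group $G$, and let $H<G$ be a closed subgroup whose identity component is neither amenable nor, modulo a compact group, simple of rank one. We prove that every measurable cocycle over the $\Gamma$-action on $G/H$, with values in any countable group, comes from a covering space of $G/H$. It follows that, up to coverings, the action can be recovered from its orbit relation, and for some $H$ from its von Neumann algebra. The theorem includes the linear actions on $\bR^n$ for all $n\ge3$, where the cases $n=3,4$ were left open by Popa and Vaes. Neither $G$ nor $H$ needs to have property (T). The main new point is that strong ergodicity forces a merely measurable cocycle to have stable holonomies.
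\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

A lattice $\Gamma<G$ acting on a homogeneous space $G/H$ tends to have no measurable symmetries other than the algebraic ones. Shalom and Steger \cite{ShSt} found this for linear actions on $\bR^n$. Furman \cite{F08} classified the isomorphisms, and the quotients and joinings with fibers of finite measure, for a family of subgroups $H$ containing a maximal unipotent subgroup. Bader, Furman, Gorodnik and Weiss \cite{BFGW} then treated general algebraic $H$. These theorems concern maps which are given to be equivariant. In a few cases it is known that the orbit relation alone determines both the group and the action. This is a consequence of the following result.

\begin{thm}[Popa--Vaes, \cite{PV}]\label{T:PV}
Let $\Gamma<\SL_n(\bR)$ be a lattice, $n\ge5$. Every measurable cocycle over the linear action $\Gamma\acts\bR^n$ with values in a countable group, or more generally in a Polish group of finite type, is cohomologous to a homomorphism.
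\end{thm}

The proof uses property (T) for the diagonal action on $\bR^n\times\bR^n$, and the rotations of $\bR^n\times\bR^n$ which commute with it. A general homogeneous space has no such rotations, and for $n=3$ the diagonal action is amenable. Popa and Vaes left the cases $n=3,4$ open, and Drimbe and Vaes \cite{DV}, working with countable targets, single them out as a challenging open problem. We show that, for countable targets, Theorem~\ref{T:PV} is an instance of a general phenomenon, for which the only obstructions are amenability and rank one.

We first describe the cocycles which exist for topological reasons. Manifolds carry the Lebesgue measure class, and identities between measurable maps are understood almost everywhere. Recall that $\alpha:\Gamma\times M\to\Lambda$ is a \emph{cocycle} if $\alpha(\gamma\gamma',y)=\alpha(\gamma,\gamma'y)\alpha(\gamma',y)$.

\begin{defn}[Flat cocycles]\label{D:flat}
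Let a countable group $\Gamma$ act smoothly on a connected manifold $M$ with universal cover $\tilde M$. Let $\hat\Gamma$ be the group of pairs consisting of an element $\gamma\in\Gamma$ and a lift of $\gamma$ to $\tilde M$. It is an extension of $\Gamma$ by $\pi_1(M)$. A measurable cocycle $\alpha:\Gamma\times M\to\Lambda$ is \emph{flat} if there are a homomorphism $\rho:\hat\Gamma\to\Lambda$ and a measurable map $f:\tilde M\to\Lambda$ such that
\begin{equation}\label{e:flat}
 \alpha(\gamma,y)=f(\hat\gamma\tilde y)\,\rho(\hat\gamma)\,f(\tilde y)^{-1}
\end{equation}
whenever $\hat\gamma$ lies over $\gamma$ and $\tilde y$ over $y$. We call the action \emph{superrigid} if all measurable cocycles with values in countable groups are flat.
\end{defn}

Thus an action is superrigid if every measurable equivariant principal bundle with countable structure group is measurably isomorphic to a topological one. For simply connected $M$ this is cocycle superrigidity with countable targets in the usual sense. In general it is equivalent to the cocycle superrigidity of $\hat\Gamma\acts\tilde M$, because $\pi_1(M)$ acts freely with a fundamental domain.

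\begin{defn}[Large subgroups]
A closed subgroup $H$ of a Lie group is \emph{large} if its identity component $H^0$ is not amenable, and has no compact normal subgroup $K$ for which the Lie algebra of $H^0/K$ is simple of real rank one.
\end{defn}

\subsection*{Cocycles over homogeneous spaces}

\begin{mthm}[{\bf Cocycle Superrigidity}]\label{T:A}
Let $G$ be a connected semi-simple Lie group with finite center and no compact factors, $\Gamma<G$ an irreducible lattice, and $H<G$ a large subgroup. Then the $\Gamma$-action on $G/H$ is superrigid.
\end{mthm}

The subgroup $H$ need not be algebraic, unimodular or connected. The following subgroups are large:
\begin{itemize}
\item the non-minimal proper parabolic subgroups, and the ``suitable'' subgroups which \cite{F08} associates to them;
\item the non-amenable reductive subgroups of real rank at least two, such as $\GL_2(\bR)<\SL_3(\bR)$ and $\SO(2,2)<\SL_4(\bR)$. These two have the Haagerup property.
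\end{itemize}

\begin{cor}\label{C:sharp}
\mbox{}
\begin{enumerate}
\item Let $\Gamma<\SL_n(\bR)$ be a lattice, $n\ge3$. Every measurable cocycle over $\Gamma\acts\bR^n$ with values in a countable group is cohomologous to a homomorphism.
\item Let $\Gamma<G$ be as in Theorem~\ref{T:A}, and let $H$ be a proper parabolic subgroup $Q$, or a suitable subgroup associated to $Q$. Then $\Gamma\acts G/H$ is superrigid if and only if $Q$ is not minimal.
\item Let $n=p+q\ge3$ and $p\ge q\ge1$. The action of $\SL_n(\bZ)$ on the space $\SL_n(\bR)/\SO(p,q)$ of quadratic forms is superrigid if and only if $q\ge2$.
\end{enumerate}
\end{cor}

By (2) and (3), neither of the two conditions in the definition of a large subgroup can be dropped. We do not claim that superrigidity fails for every $H$ of rank one. Nor do we treat non-discrete targets of finite type: the countability of $\Lambda$ is used throughout.

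\subsection*{Orbit relations and von Neumann algebras}

Two ergodic actions are \emph{stably orbit equivalent} if their orbit relations become isomorphic after restriction to sets of positive measure. An action $\Lambda\acts Y$ is \emph{induced} from $\Lambda_0\acts Y_0$ if $Y$ is the disjoint union of the sets $\lambda Y_0$, $\lambda\in\Lambda/\Lambda_0$. Induction does not change the stable orbit equivalence class.

\begin{mthm}[{\bf Orbit Equivalence Superrigidity}]\label{T:B}
In the setting of Theorem~\ref{T:A} let $H\ne G$ and $M=G/H$. Let $\Lambda\acts Y$ be any essentially free, ergodic, nonsingular action of a countable group which is stably orbit equivalent to $\Gamma\acts M$. Then:
\begin{enumerate}
\item $\Lambda\acts Y$ is induced from an action isomorphic to $\hat\Gamma/N\acts\tilde M/N$, where $N\triangleleft\hat\Gamma$ is a normal subgroup whose orbits admit a measurable transversal;
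\item if $\pi_1(M)$ is finite, then $N$ is finite;
\item if $M$ is simply connected and $G$ has trivial center, then $\Lambda\acts Y$ is induced from $\Gamma\acts M$ itself.
\end{enumerate}
\end{mthm}

For instance, (3) applies to $\SL_3(\bZ)\acts\bR^3$.

\begin{mthm}[{\bf W$^*$-Superrigidity}]\label{T:C}
In the setting of Theorem~\ref{T:B}, let $G$ have trivial center and let $H$ be a direct product of at least two connected simple Lie groups of real rank one. Then the conclusions of Theorem~\ref{T:B} hold for every essentially free, ergodic, nonsingular action such that $L^\infty(Y)\rtimes\Lambda$ is stably isomorphic to $L^\infty(G/H)\rtimes\Gamma$.
\end{mthm}

An example is the infinite measure preserving action of $\SL_5(\bZ)$ on the simply connected space $\SL_5(\bR)/(\SL_2(\bR)\times\SL_2(\bR))$. Up to induction, it is the only free action giving its ${\rm II}_\infty$ factor.

\subsection*{Actions with a finite invariant measure}

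The method also applies to the standard probability measure preserving actions.

\begin{mthm}[{\bf Finite Volume: Cocycle Superrigidity}]\label{T:D}
The following actions are superrigid, and satisfy conclusion {\rm(1)} of Theorem~\ref{T:B}.
\begin{enumerate}
\item $\Delta\acts\bR^n/\bZ^n$, where $\Delta<\SL_n(\bZ)$ is a lattice in a connected simple group $S<\SL_n(\bR)$ of real rank at least two with no non-zero fixed vector.
\item $\Delta\acts G/\Gamma$, where $\Gamma$ is a lattice in any connected Lie group $G$, and $\Delta$ is a lattice in a connected simple subgroup $S<G$, with finite center and real rank at least two, which is ergodic on $G/\Gamma$.
\item $\Delta\acts G/\Gamma$, where $\Gamma<G$ are as in Theorem~\ref{T:A}, and $\Delta=\Delta_1\times\Delta_2$ is a discrete subgroup of $G$ with $\Delta_1$ non-amenable and $\Delta_2$ not a torsion group.
\end{enumerate}
\end{mthm}

Part (3) covers groups as small as $F_2\times\bZ$. In (1) and (2), orbit equivalence rigidity among probability measure preserving actions is due to Furman \cite{F99}, who also described the cocycles of finite covolume \cite{F07}. Both results rest on Zimmer's theorem for algebraic targets \cite{Zimmer}. Arbitrary cocycles were classified in \cite{PV} for $\SL_n(\bZ)\acts\bR^n/\bZ^n$, $n\ge5$.

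\subsection*{Earlier work and the idea of the proof}

Cocycles over $\Gamma\acts G/H$ correspond to cocycles over $H\acts G/\Gamma$. The problem is to extend the latter from $H$ to the universal cover of $G$. Following Popa \cite{Po07,Po08}, one can hope to extend a cocycle in the directions which \emph{commute} with $H$. This was done using property (T) by Ioana \cite{Io11,Io17} and Furman \cite[Theorem 5.21]{F11}, and using strong ergodicity by Gaboriau, Ioana and Tucker-Drob \cite{GITD}. The closest predecessor of Theorems~\ref{T:A}--\ref{T:C}, besides \cite{PV}, is the work of Drimbe and Vaes \cite{DV}. In our notation they treat subgroups $H$ containing a \emph{direct factor} of $G$ which has property (T) or is itself a product.

When $G$ is simple, most directions do not commute with $H$. For H\"older cocycles one would use stable holonomies, as in the work of Katok--Spatzier \cite{KaSp} and Damjanovi\'c--Katok \cite{DK}. But a measurable cocycle comes with no summable modulus of continuity. Our main step, Theorem~\ref{T:unif}, shows that the holonomies of an element exist anyway, provided that it commutes with a strongly ergodic group $L$. As in \cite{GITD}, we apply strong ergodicity to the sets where the cocycle disagrees with its translates. These sets are no longer almost invariant, since $L$ moves the direction of translation. We show that their \emph{average} over a small ball is almost invariant, although $L$ distorts the ball. A majority argument, in the spirit of \cite{BLR}, then recovers the individual sets from the average.

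\subsection*{Organization of the paper}
Section~\ref{S:prelim} sets up the language of lifts. Holonomies are constructed in Section~\ref{S:hol}. In Section~\ref{S:glue} we assemble them, and extend cocycles from a copy of $\mathfrak{gl}_2(\bR)$ to the ambient group. Section~\ref{S:unip} deals with subgroups having a unipotent normal subgroup. The results stated above are deduced in Section~\ref{S:proofs}.

\section{Preliminaries}\label{S:prelim}

In Sections~\ref{S:prelim}--\ref{S:glue}, $G$ is any connected Lie group, $\fg$ is its Lie algebra, and $G$ acts on a standard probability space $(X,\mu)$ preserving $\mu$. We fix a countable group $\Lambda$. An element $Z\in\fg$ is \emph{hyperbolic} if $\ad Z$ is diagonalizable over $\bR$, and \emph{nilpotent} if $\ad Z$ is nilpotent. We abbreviate $\Ad(g)Y$ to $gY$.

\subsection{Strong ergodicity}
A subgroup $L<G$ is \emph{strongly ergodic} if, for every uniformly bounded sequence of functions $\varphi_j$ on $X$,
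\[
 \|\varphi_j\circ\ell-\varphi_j\|_1\to0\ \text{ for each }\ell\in L
 \qquad\Longrightarrow\qquad \Big\|\varphi_j-\int\varphi_j\Big\|_1\to0 .
\]
This holds if $L$ is closed and has no almost invariant vectors in $L^2_0(X)$. For a semi-simple group with finite center we shall use two conditions on the action:
\begin{itemize}
\item[(M1)] every unbounded subgroup is ergodic;
\item[(M2)] every closed non-amenable subgroup is strongly ergodic.
\end{itemize}
Both hold for $X=G/\Gamma$ in Theorem~\ref{T:A}, and for every ergodic action of a simple group of real rank at least two. Indeed, (M1) is Moore's theorem \cite{Zimmer}. For (M2), a tensor power of $L_0^2(X)$ is contained in a multiple of the regular representation, so only amenable closed subgroups can have almost invariant vectors. This is the strong spectral gap property: see \cite{KS} and its references for irreducible lattices, and \cite{Cowling} for simple groups of higher rank. (For lattices it is enough to know this in the adjoint case, since strong ergodicity passes to ergodic finite extensions.)

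\subsection{Bundle automorphisms}
Let $\sA$ be the group of transformations of $X\times\Lambda$, modulo null sets, of the form
\[
 T(x,\lambda)=(\bar Tx,\;c(T,x)\lambda),
\]
where $\bar T\in G$ is part of the data and $c(T,\cdot):X\to\Lambda$ is measurable. We say that $T$ lies \emph{over} $\bar T$. We view $G$ as the subgroup of $\sA$ where $c\equiv e$, and write $\sN$ for the kernel of $T\mapsto\bar T$. The topology of $G$ and convergence in measure make $\sA=\sN\rtimes G$ a Polish group.

For $T,T'$ over the same element put $d(T,T')=\mu\{x: c(T,x)\ne c(T',x)\}$. This is a complete metric on each fiber, and it is invariant under left and right multiplication by \emph{all} of $\sA$. For $T\in\sA$ and $g\in G$ let
\[
 D(T,g)=\{x: c(T,gx)\neq c(T,x)\},\qquad \delta(T,g)=\mu(D(T,g)).
\]
Then $\delta(T,g)=d(TgT^{-1},\bar Tg\bar T^{-1})$, and $\delta(T,g)\to0$ as $g\to e$.

Since $c(ST,x)=c(S,\bar Tx)c(T,x)$, almost no point lies in exactly one of the three sets
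\[
 D(ST,g),\qquad D(T,g),\qquad \bar T^{-1}D(S,\bar Tg\bar T^{-1}).
\]
In particular
\begin{equation}\label{e:step}
 \mu\big(D(ST,g)\sd D(T,g)\big)\le\delta(S,\bar Tg\bar T^{-1}).
\end{equation}
If $ST=T'S$ and $\ell=\bar S$, then applying the same observation to both products gives
\begin{equation}\label{e:equiv}
 \mu\big(D(T,g)\sd\ell^{-1}D(T',\ell g\ell^{-1})\big)\le\delta(S,g)+\delta(S,\bar Tg\bar T^{-1}).
\end{equation}

\subsection{Lifts}
\begin{defn}
Let $\fh\subset\fg$ be a subalgebra and $\tilde H$ the simply connected group with Lie algebra $\fh$. A \emph{lift} of $\fh$ is a continuous homomorphism $\sigma:\tilde H\to\sA$ lying over the natural map $\tilde H\to G$. For $Y\in\fh$ we write $\sigma(Y)$ for $\sigma(\exp Y)$. An element $T\in\sA$ \emph{preserves} $\sigma$ if $\bar T\fh=\fh$ and $T\sigma(Y)T^{-1}=\sigma(\bar TY)$ for all $Y\in\fh$.

A subgroup $\sC<\sA$ is \emph{separated} if $d(\phi,1)=1$ for all $\phi\ne1$ in $\sC\cap\sN$.
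\end{defn}

\begin{exmp}\label{E:sep}
If $\phi\in\sN$ commutes with $T$, then the set $\{x:c(\phi,x)\ne e\}$ is $\bar T$-invariant. So the centralizer $C(T)$ is separated when $\bar T$ is ergodic. Likewise, if $\sigma$ is a lift of $\fr$ and $\exp\fr$ is ergodic, the elements preserving $\sigma$ form a separated group. Finally, the contraction group
\[
 \con(T)=\{S\in\sA: T^nST^{-n}\to1\text{ as }n\to+\infty\}
\]
meets $\sN$ trivially, by the invariance of $d$. So it is separated, and contains at most one element over each $g\in G$. It is normalized by $C(T)$.
\end{exmp}

The next lemma is the monodromy argument of \cite[Theorem 5.21]{F11}.

\begin{lem}[Monodromy]\label{L:sep}
Let $\sC$ be separated and let $\fh\subset\fg$ be a subalgebra.
\begin{enumerate}
\item There is at most one lift of $\fh$ with values in $\sC$.
\item Such a lift exists if, for some basis $Y_1,\dots,Y_k$ of $\fh$ and all small $t$, there are $s_i(t)\in\sC$ over $e^{tY_i}$ with $s_i(t)\to1=s_i(0)$ as $t\to0$.
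\end{enumerate}
\end{lem}
\begin{proof}
For two such lifts, $\sigma(Y)^{-1}\sigma'(Y)\in\sC\cap\sN$ tends to $1$ as $Y\to0$. So it equals $1$ for small $Y$, which proves (1). For (2), define $s$ near $e\in\tilde H$ by $s(\prod\exp t_iY_i)=\prod s_i(t_i)$. In the same way $s(hh')^{-1}s(h)s(h')=1$ for small $h,h'$. A local homomorphism of a simply connected group extends to a homomorphism, and this one is continuous at $e$.
\end{proof}

\begin{lem}[Uniqueness]\label{L:uniq}
Let $Z\in\fh$ be hyperbolic with $e^Z$ ergodic. Two lifts $\sigma,\sigma'$ of $\fh$ with $\sigma(Z)=\sigma'(Z)$ coincide.
\end{lem}
\begin{proof}
Put $T=\sigma(Z)$. On a line spanned by an eigenvector of $\ad Z$, both lifts take values in $\con(T)$, $C(T)$ or $\con(T^{-1})$, according to the sign of the eigenvalue. By Lemma~\ref{L:sep} they agree there. These lines span $\fh$.
\end{proof}

\subsection{Two auxiliary Lemmas}
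The first is a standard tool of the subject, cf.\ \cite{Po07,Io11}.

\begin{lem}[Close cocycles]\label{L:close}
Let $\sigma,\sigma':R\to\sA$ be homomorphisms lying over the same homomorphism $R\to G$, whose image is ergodic. Then the function $u\mapsto1-d(\sigma(u),\sigma'(u))$ is positive definite. If $d(\sigma(u),\sigma'(u))\le\eps<1/8$ for all $u\in R$, then $\sigma'=\phi\sigma\phi^{-1}$ for some $\phi\in\sN$ with $d(\phi,1)\le8\eps$.
\end{lem}
\begin{proof}
Let $R$ act on $X\times\Lambda$ by $u(x,\lambda)=(ux,\,c(\sigma'(u),x)\lambda\, c(\sigma(u),x)^{-1})$. The function in question is the matrix coefficient of $\xi_0=1_{X\times\{e\}}\in L^2(X\times\Lambda)$. The vector $\xi$ of least norm in the closed convex hull of $R\xi_0$ is invariant. It satisfies $\xi\ge0$, $\sum_\lambda\xi(x,\lambda)\le1$ and $\|\xi-\xi_0\|^2\le2\eps$. So for each $x$ there is at most one $\lambda=\phi(x)$ with $\xi(x,\lambda)>1/2$, and $\phi(x)=e$ outside a set of measure at most $8\eps$. By ergodicity $\phi$ is defined almost everywhere. The invariance of its graph is the required identity.
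\end{proof}

The second is a form of Furstenberg's lemma. A function $\Phi\in L^\infty(E)$ on a finite dimensional real vector space is of \emph{positive type} if $\iint\theta(Y)\overline{\theta(Y')}\Phi(Y-Y')\ge0$ for all $\theta\in C_c(E)$.

\begin{lem}\label{L:furst}
Let a group $L$ act linearly on $E$, and let $\Phi\in L^\infty(E)$ be $L$-invariant and of positive type. Then $\Phi$ is a.e.\ the Fourier transform of a finite measure $\eta$ on $E^*$, concentrated on the functionals with bounded $L$-orbit. If $L$ is generated by elements acting unipotently, these functionals are fixed by $L$.
\end{lem}
\begin{proof}
By Bochner's theorem $\eta$ exists and is unique, hence $L$-invariant. Let $F$ be the span of its support. If $L$ were unbounded on $F$, we could find $\ell_k$ with $\|\ell_k|_F\|\to\infty$ and $\ell_k|_F/\|\ell_k|_F\|\to A\ne0$. Then $\ell_k\xi\to\infty$ for $\xi\in F\setminus\ker A$. By invariance $\eta$ would be concentrated on $\ker A$, a contradiction. Finally, a bounded orbit of a unipotent transformation is a point.
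\end{proof}

\section{Holonomies of measurable cocycles}\label{S:hol}

For $a\in G$ consider the subalgebras
\[
 \fz(a)=\{Y\in\fg: aY=Y\},\qquad \fu(a)=\{Y\in\fg: a^nY\to0\text{ as }n\to+\infty\}.
\]

\begin{thm}[Uniform continuity]\label{T:unif}
Let $T\in\sA$ lie over $a$. Suppose that $T$ commutes with a subgroup of $\sA$ whose image $L<G$ is strongly ergodic. Let $\fw$ be $\fz(a)$ or $\fu(a)$. Then
\[
 \sup_{n\ge0}\,\delta(T^n,e^Y)\longrightarrow0\qquad\text{as }Y\to0\text{ in }\fw .
\]
\end{thm}

\begin{proof}
Write $D_n(Y)=D(T^n,e^Y)$ and $\delta_n(Y)=\mu(D_n(Y))$. The subalgebra $\fw$ is $L$-invariant, and the operators $\Ad a^n$, $n\ge0$, are uniformly bounded on it. Hence \eqref{e:step} and \eqref{e:equiv} show that, as $Y\to0$ in $\fw$,
\begin{gather}
 \sup_{n\ge0}|\delta_{n+1}(Y)-\delta_n(Y)|\to0,\label{e:slow}\\
 \sup_{n\ge0}\mu\big(D_n(Y)\sd\ell^{-1}D_n(\ell Y)\big)\to0\qquad\text{for each }\ell\in L.\label{e:L}
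\end{gather}
On the subspace $F\subset\fw^*$ of functionals with bounded orbit, $L$ acts through a relatively compact group. Choose an $L$-invariant inner product on $F$, extend it to $\fw^*$, and give $\fw$ the dual norm. Let $B\subset\fw$ be the unit ball, $\beta$ the uniform probability density on $B$, and $\ell\beta$ the density of its push-forward by $\ell$. The Fourier transform $\hat\beta$ is radial, so
\begin{equation}\label{e:radial}
 \widehat{\ell\beta}=\hat\beta\quad\text{on }F\qquad(\ell\in L).
\end{equation}
For $r>0$ put
\[
 \varphi_{n,r}(x)=\int\beta(Y)\,1_{D_n(rY)}(x)\,dY,\qquad p(n,r)=\int\varphi_{n,r}\,d\mu .
\]

\begin{clm}\label{C:const}
$\sup_{n\ge0}\|\varphi_{n,r}-p(n,r)\|_1\to0$ as $r\to0$.
\end{clm}

Take any sequences $n_j\ge0$ and $r_j\to0$. By strong ergodicity it suffices to show that, along a subsequence, $\varphi_{n_j,r_j}$ is asymptotically invariant under each $\ell\in L$. Pass to a subsequence along which the functions $\Phi_j(Y)=1-\delta_{n_j}(r_jY)$ converge weak-$*$ in $L^\infty(\fw)$. By \eqref{e:L} the limit $\Phi$ is $L$-invariant.

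Let $k_j(x)\in\ell^2(\Lambda)$ be the basis vector at $c(T^{n_j},x)$. For a bounded, compactly supported function $\theta$ on $\fw$ define
\begin{align*}
 k_j[\theta](x)&=\int\theta(Y)\,k_j(e^{r_jY}x)\,dY,\\
 \varphi_j[\theta](x)&=\int\theta(Y)1_{D_{n_j}(r_jY)}(x)\,dY=\int\theta-\big\langle k_j[\theta](x),k_j(x)\big\rangle .
\end{align*}
Define $m_r(Y,Y')\in\fw$ by $e^{rY}e^{-rY'}=e^{r\,m_r(Y,Y')}$, using the Campbell--Hausdorff series. As $r\to0$, $m_r(Y,Y')$ converges to $Y-Y'$ in $C^1$ on compact sets. So the push-forward of $\theta(Y)\,dY$ under $m_r(\cdot,Y')$ converges in $L^1$ to its translate by $-Y'$. Therefore, in $L^2(X;\ell^2(\Lambda))$,
\begin{align*}
 \|k_j[\theta]\|^2&=\iint\theta(Y)\overline{\theta(Y')}\,\Phi_j(m_{r_j}(Y,Y'))\,dY\,dY'\\
 &\longrightarrow\iint\theta(Y)\overline{\theta(Y')}\,\Phi(Y-Y')\,dY\,dY'.
\end{align*}
Thus $\Phi$ is of positive type. By Lemma~\ref{L:furst} the limit equals $\int|\hat\theta|^2d\eta$, with $\eta$ concentrated on $F$. Taking $\theta=\ell\beta-\beta$ and using \eqref{e:radial}, we get
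\[
 \|\varphi_j[\ell\beta]-\varphi_j[\beta]\|_2\le\|k_j[\ell\beta-\beta]\|\to0 .
\]
On the other hand \eqref{e:L} gives $\|\varphi_j[\beta]-\varphi_j[\ell\beta]\circ\ell\|_1\to0$. Since $\varphi_j[\beta]=\varphi_{n_j,r_j}$, the claim follows.

\begin{clm}\label{C:major}
Let $\kappa=4^{-\dim\fw}/6$. For all small $r$, all $n\ge 0$ and all $Y\in B$,
\[
 \delta_n(rY)\le2\,\mu\{\varphi_{n,r}\ge2\kappa\}.
\]
\end{clm}

Let $B'\subset B$ be the ball of radius $1/4$ about $Y/2$. For $r$ small, independently of $Y$, the map $Y'\mapsto Y''=m_r(Y',Y)$ sends $B'$ injectively into $B$ with Jacobian at least $1/2$. Let $x\in D_n(rY)$ and $x'=e^{rY}x$, so that $c(T^n,\cdot)$ takes different values at $x$ and $x'$. Its value at $e^{rY'}x=e^{rY''}x'$ differs from at least one of them. Integrating over $Y'\in B'$ gives $\varphi_{n,r}(x)+2\varphi_{n,r}(x')\ge6\kappa$. So $x$ or $x'$ lies in $\{\varphi_{n,r}\ge2\kappa\}$, which proves the claim.

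\medskip

Fix $0<\eps<\kappa/2$. By the two claims and \eqref{e:slow}, there is $r>0$ such that for every $n\ge0$
\[
 p(n,r)\le\kappa\quad\Longrightarrow\quad\sup_{Y\in B}\delta_n(rY)\le\eps\quad\Longrightarrow\quad p(n+1,r)\le\kappa .
\]
As $p(0,r)=0$, induction gives $\delta_n(rY)\le\eps$ for all $n\ge0$ and $Y\in B$.
\end{proof}

\begin{cor}[Holonomies]\label{C:hol}
Let $T$ be as in Theorem~\ref{T:unif}.
\begin{enumerate}
\item $\fu(a)$ has a lift with values in $\con(T)$.
\item If $a$ is ergodic, then $\fz(a)$ has a lift with values in $C(T)$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) For $g\in G$ let $s_n(g)=T^{-n}(a^nga^{-n})T^n$. This element lies over $g$, and $s_n$ is a homomorphism. For $Y\in\fu(a)$,
\[
 d\big(s_{n+k}(e^Y),s_n(e^Y)\big)=\delta(T^k,e^{a^nY}),
\]
which tends to $0$ as $n\to\infty$, uniformly in $k\ge0$. So $s_n$ converges to a homomorphism $s$ on the group generated by $\exp\fu(a)$. Taking $n=0$ shows that $s(e^Y)\to1$ as $Y\to0$, so $s$ is a lift. Finally $T^ns(e^Y)T^{-n}=s(e^{a^nY})\to1$.

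(2) For $Y\in\fz(a)$ we have $d(T^n,e^YT^ne^{-Y})=\delta(T^{|n|},e^Y)$ for all $n\in\bZ$. By Theorem~\ref{T:unif} and Lemma~\ref{L:close}, for small $Y$ there is $\phi_Y\in\sN$ with $\phi_Ye^Y\in C(T)$, and $\phi_Y\to1$ as $Y\to0$. Now apply Lemma~\ref{L:sep}.
\end{proof}

\section{Extension from subalgebras of rank two}\label{S:glue}

\begin{thm}[Extension from $\mathfrak{gl}_2$]\label{T:gl2}
Let $\fl\subset\fg$ be isomorphic to $\mathfrak{sl}_2(\bR)$, with analytic subgroup $L$, and let $Z_0\ne0$ be a hyperbolic element commuting with $\fl$. Let $\fa$ be the plane spanned by $Z_0$ and the diagonal subalgebra of $\fl$. Assume that $L$ is strongly ergodic, and that $e^Z$ is ergodic for all $Z\in\fa\setminus\{0\}$.

Then every lift $\sigma$ of $\fl\oplus\bR Z_0$ extends to a lift of $\fg$.
\end{thm}

\begin{proof}
Put $T_Z=\sigma(Z)$ for $Z\in\fa$. Choose a basis $Y_1,\dots,Y_k$ of $\fg$ consisting of weight vectors, $[Z,Y_i]=\chi_i(Z)Y_i$.

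\begin{clm}
There are continuous one-parameter subgroups $s_i(t)\in\sA$ over $e^{tY_i}$ with
\begin{equation}\label{e:weights}
 T_Z\,s_i(t)\,T_Z^{-1}=s_i(e^{\chi_i(Z)}t)\qquad(Z\in\fa).
\end{equation}
\end{clm}

The elements $T_{Z_0}^{\pm1}$ commute with the lift of $\fl$, so Corollary~\ref{C:hol} applies to them. If $\chi_i(Z_0)<0$, take $s_i(t)\in\con(T_{Z_0})$. Both sides of \eqref{e:weights} lie in $\con(T_{Z_0})$ over the same element, so they agree. If $\chi_i(Z_0)>0$, use $T_{Z_0}^{-1}$. If $\chi_i(Z_0)=0$, use the lift of $\fz(e^{Z_0})$ in $C(T_{Z_0})$. It extends $\sigma$ by Lemma~\ref{L:sep}(1), which gives \eqref{e:weights} in this case and proves the claim.

\medskip

For $Z\in\fa\setminus\{0\}$ write $\fg=\fg_Z^-\oplus\fg^0_Z\oplus\fg^+_Z$ according to the sign of $\chi_i(Z)$. By \eqref{e:weights} the corresponding $s_i(t)$ lie in $\con(T_Z)$, $C(T_Z)$ and $\con(T_Z^{-1})$. By Lemma~\ref{L:sep} the three subalgebras have lifts $s_Z^-,s_Z^0,s_Z^+$ with values in these groups, each of which restricts to $s_i$ on the basis lines it contains. Consequently any two of these lifts, for the same or different $Z$, agree on the intersection of their domains.

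Every $g\in G$ near $e$ is uniquely a product $u^-zu^+$ of small elements of $\exp\fg_Z^-$, $\exp\fg_Z^0$ and $\exp\fg_Z^+$. Define the germ of a continuous section by
\[
 s_Z(g)=s_Z^-(u^-)\,s_Z^0(z)\,s_Z^+(u^+).
\]

\begin{clm}
The germ $s=s_Z$ does not depend on $Z$.
\end{clm}

If $Z'$ is close to $Z$, then $\fg_Z^\pm\subset\fg_{Z'}^\pm$ and $\fg^0_{Z'}\subset\fg_Z^0$. Write $z=v^-z'v^+$ with $v^\pm\in\exp(\fg_Z^0\cap\fg_{Z'}^\pm)$ and $z'\in\exp\fg^0_{Z'}$. Since the lifts agree on intersections,
\[
 s_Z(g)=s_{Z'}^-(u^-v^-)\,s_{Z'}^0(z')\,s_{Z'}^+(v^+u^+)=s_{Z'}(g).
\]
So the germ is a locally constant function of $Z$. The claim follows because $\fa\setminus\{0\}$ is connected.

\medskip

Given $i$, choose $Z\ne0$ with $\chi_i(Z)=0$. Then $s_i(t)$ normalizes $\con(T_Z)$, so it conjugates $s_Z^-(u^-)$ to $s_Z^-(e^{tY_i}u^-e^{-tY_i})$. Hence
\[
 s(e^{tY_i}g)=s_i(t)\,s(g)
\]
for small $t$ and $g$. Writing a small $g'$ as $\prod e^{t_iY_i}$, we get $s(g'g)=\prod s_i(t_i)\cdot s(g)=s(g')s(g)$. Thus $s$ is a local homomorphism, and defines a lift of $\fg$. On $\fl\oplus\bR Z_0\subset\fg^0_{Z_0}$ both $s$ and $\sigma$ take values in $C(T_{Z_0})$, so they agree.
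\end{proof}

\section{Unipotent normal subgroups}\label{S:unip}

In this section $G$ is semi-simple with finite center, and its action satisfies (M1) and (M2). We fix a subalgebra $\fl\cong\mathfrak{sl}_2(\bR)$. Its analytic subgroup $L$ is closed and non-amenable, hence strongly ergodic. Our goal is the following.

\begin{thm}\label{T:unip}
Let $\fr\ne0$ be an abelian subalgebra of nilpotent elements, normalized by $\fl$, and let $\sigma$ be a lift of $\fl+\fr$. Then $\sigma|_\fl$ extends to a lift of $\fl\oplus\bR Z$, for some hyperbolic $Z\ne0$ commuting with $\fl$.
\end{thm}

We begin with the case where $Z$ can be chosen to normalize the abelian subalgebra. This case is enough for the action on $\bR^3$.

\begin{lem}[Dilations]\label{L:dil}
Let $\fw\neq0$ be an abelian subalgebra of nilpotent elements which is an irreducible $\fl$-module. Let $Z\ne0$ commute with $\fl$ and normalize $\fw$. If $\sigma$ is a lift of $\fl+\fw$, then $\sigma|_\fl$ extends to a lift of $\fl\oplus\bR Z$.
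\end{lem}
\begin{proof}
The formula $\sigma_t(Y)=e^{-tZ}\sigma(e^{tZ}Y)e^{tZ}$ defines lifts of $\fl+\fw$, which converge to $\sigma$ uniformly on compact sets as $t\to0$. We claim that
\begin{equation}\label{e:dil}
 \sup_{w\in\fw}d(\sigma_t(w),\sigma(w))\to0 .
\end{equation}
If $\fw$ is a non-trivial module, then $L$ preserves no probability measure on the projective space of $\fw^*$. So the pair $(\tilde L\ltimes\fw,\fw)$ has relative property (T) \cite{Burger,CT}: continuous normalized positive definite functions which tend to $1$ uniformly on compact sets do so uniformly on $\fw$ \cite{Jol}. By Lemma~\ref{L:close} this gives \eqref{e:dil}.

If $\fw$ is trivial we argue as in \cite{GITD}. Let $E_t(w)$ be the set where $c(\sigma_t(w),\cdot)\ne c(\sigma(w),\cdot)$. For $\ell\in\tilde L$, commutation and the cocycle identity give
\[
 \mu\big(E_t(w)\sd\ell^{-1}E_t(w)\big)\le2d(\sigma_t(\ell),\sigma(\ell)).
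\]
The function $w\mapsto\mu(E_t(w))$ is continuous and vanishes at $0$. If \eqref{e:dil} failed, we could choose $t_j\to0$ and $w_j$ with $\mu(E_{t_j}(w_j))$ equal to a constant in $(0,1)$. This contradicts strong ergodicity.

By \eqref{e:dil} and Lemma~\ref{L:close} there are $\phi_t\in\sN$, tending to $1$, such that $e^{tZ}\phi_t$ preserves $\sigma|_\fw$. The elements preserving $\sigma|_\fw$ form a separated group containing the lift of $\fl$, and Lemma~\ref{L:sep} applies.
\end{proof}

In general we first replace $\fr$ by another abelian subalgebra.

\begin{prop}[Commuting subalgebras]\label{P:comm}
Let $\fr$ and $\sigma$ be as in Theorem~\ref{T:unip}, and let $\fw$ be an abelian subalgebra normalized by $\fl$, with $[\fr,\fw]=0$. Then $\sigma|_\fl$ extends to a lift of $\fl+\fw$.
\end{prop}

\begin{proof}
For $u\in\fr$ and $w\in\fw$ write $D(u,w)=D(\sigma(u),e^w)$ and $\delta(u,w)=\mu(D(u,w))$. Note that $\delta(u,w)=d(\sigma(u),e^w\sigma(u)e^{-w})$. It suffices to prove that
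\begin{equation}\label{e:goal}
 \sup_{u\in\fr}\delta(u,w)\to0\qquad\text{as }w\to0 .
\end{equation}
Indeed, Lemma~\ref{L:close} then gives elements over $e^w$ which preserve $\sigma|_\fr$ and tend to $1$, and Lemma~\ref{L:sep} applies as before.

Fix Euclidean norms on $\fr$ and $\fw$, and a jointly measurable version $c(u,x)$ of $c(\sigma(u),x)$. The function $\delta$ is continuous, and vanishes when $u=0$ or $w=0$. Let $\Delta(\rho,r)$ be its maximum on $\{|u|\le\rho,\,|w|\le r\}$, and let $\varphi_{\rho,r}(x)$ be the average of $1_{D(u,w)}(x)$ over the same set. We use four properties.
\begin{itemize}
\item[(a)] $\mu(D(u,w)\sd D(u',w))\le\delta(u-u',w)$, and likewise in $w$. In particular $\delta$ is subadditive in each variable.
\item[(b)] For fixed $u$ there are unit vectors $k_w(x)\in\ell^2(\Lambda)$ with
\[
 \langle k_w(x),k_0(x)\rangle=1-1_{D(u,w)}(x),\qquad \int\langle k_w,k_{w'}\rangle\,d\mu=1-\delta(u,w-w'),
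\]
and likewise with the roles of $u$ and $w$ exchanged.
\item[(c)] For each $\ell\in L$, $\ \sup_u\mu(D(u,w)\sd\ell^{-1}D(\ell u,\ell w))\to0$ as $w\to0$.
\item[(d)] $\Delta(\rho,r)\le4\mu\{\varphi_{\rho,r}\ge2\kappa\}$, where $\kappa=2^{-\dim\fr-\dim\fw-3}$.
\end{itemize}
Here (a) follows from \eqref{e:step} and the definition, and (c) from \eqref{e:equiv}. In (b) take the basis vector at $c(u,e^wx)$ when $w$ varies, and at $c(u,e^wx)^{-1}c(u,x)$ when $u$ varies.

For (d), fix $x$ and put $F(u,w)=c(u,e^wx)$. Call $(u_1,w_1)$ \emph{consistent} with $(u_2,w_2)$ if
\[
 F(u_1,w_1)=F(u_1,w_2)\,F(u_2,w_2)^{-1}F(u_2,w_1).
\]
By the cocycle identity this means that $e^{u_1+w_1}x\notin D(u_2-u_1,w_2-w_1)$. Suppose that all four points of $\{0,u\}\times\{0,w\}$ are consistent with the same $(u_2,w_2)$. Then on these four points $F$ is a function of the first variable times a function of the second, and so $x\notin D(u,w)$. Now let $x\in D(u,w)$ with $|u|\le\rho$, $|w|\le r$. Integrate over $(u_2,w_2)$ in the product of the balls of radii $\rho/2$, $r/2$ about $u/2$, $w/2$. We find that the values of $\varphi_{\rho,r}$ at $x$, $e^ux$, $e^wx$, $e^{u+w}x$ add up to at least $8\kappa$. This proves (d).

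Suppose that \eqref{e:goal} fails. By continuity there are $0<\eps\le\kappa$, $r_j\to0$ and $\rho_j>0$ with $\Delta(\rho_j,r_j)=\eps$.

\begin{clm}\label{C:equi}
Both $\limsup_j\Delta(\rho_j,sr_j)$ and $\limsup_j\Delta(s\rho_j,r_j)$ tend to $0$ as $s\to0$.
\end{clm}

We treat the first quantity. The argument for the second is the same with $u$ and $w$ exchanged; in both cases (c) applies because $r_j\to0$. Suppose that along a subsequence $\Delta(\rho_j,s_jr_j)\ge\eps'>0$, where $s_j\to0$.

By (b), $w\mapsto1-\delta(\rho_ju,r_jw)$ is the Fourier transform of a probability measure $\eta_{j,u}$ on $\fw^*$. Put $\eta_j=\int e^{-|u|^2}\eta_{j,u}\,du$. Let $K_j\to\infty$ so slowly that there are $K_j$ values $t\in[s_j,1]$ for which the annuli $\{K_j^{-1}\le t|\xi|\le K_j\}$ are pairwise disjoint. For one of these values, $t_j$, the annulus has $\eta_j$-measure $O(1/K_j)$. Set
\[
 D_j(u,w)=D(\rho_ju,t_jr_jw),\qquad\Phi_j(u,w)=1-\mu(D_j(u,w)),
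\]
and pass to a subsequence along which $\Phi_j\to\Phi$ weak-$*$. If $\theta'\in L^1(\fw)$ has integral $0$, then its Fourier transform vanishes at $0$ and at infinity. Hence
\[
 \int e^{-|u|^2}\Big|\int\theta'(w)\Phi_j(u,w)\,dw\Big|\,du\le\int|\widehat{\theta'}(t_j\xi)|\,d\eta_j(\xi)\to0 .
\]
So $\Phi=\Phi(u)$ does not depend on $w$. It is of positive type by (b), and $L$-invariant by (c). By Lemma~\ref{L:furst} it is the Fourier transform of a measure $\eta$ on the $L$-fixed functionals.

Let $\varphi_j[\theta,\theta']=\iint\theta(u)\theta'(w)1_{D_j(u,w)}\,du\,dw$, and let $\beta,\beta'$ be the uniform probability densities on the unit balls. Fix $\ell\in L$ and put $\theta=\ell\beta-\beta$, $\theta'=\ell\beta'-\beta'$. By (b) and the Cauchy--Schwarz inequality,
\begin{align*}
 \|\varphi_j[\ell\beta,\theta']\|_2^2&\le\iiint(\ell\beta)(u)\,\theta'(w)\theta'(w')\,\Phi_j(u,w-w')\longrightarrow0,\\
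 \|\varphi_j[\theta,\beta']\|_2^2&\le\iiint\beta'(w)\,\theta(u)\theta(u')\,\Phi_j(u-u',w)\longrightarrow\int|\hat\theta|^2d\eta=0 .
\end{align*}
By (c), $\varphi_j[\beta,\beta']-\varphi_j[\ell\beta,\ell\beta']\circ\ell\to0$ in $L^1$. So the functions $\varphi_j[\beta,\beta']=\varphi_{\rho_j,t_jr_j}$ are asymptotically $L$-invariant, and therefore asymptotically constant. Their integrals are at most $\eps\le\kappa$. Thus (d) gives $\Delta(\rho_j,t_jr_j)\to0$, whereas $\Delta(\rho_j,t_jr_j)\ge\eps'$. This proves the claim.

\medskip

Now put $E_j(u,w)=D(\rho_ju,r_jw)$. By (a) and Claim~\ref{C:equi}, the maps $(u,w)\mapsto1_{E_j(u,w)}\in L^2(X)$ are equicontinuous on compact sets. Along a subsequence the kernels $\mu(E_j(u,w)\cap E_j(u',w'))$ converge locally uniformly. The limit is a continuous positive definite kernel, and it is $L$-invariant by (c). It yields a unitary representation $\pi$ of $L$, and vectors $\xi(u,w)$ depending continuously on $(u,w)$, with $\pi(\ell)\xi(u,w)=\xi(\ell u,\ell w)$. Writing $\delta_\infty(u,w)=\lim\mu(E_j(u,w))$, we have
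\begin{equation}\label{e:xi}
 \|\xi(u,w)-\xi(u',w)\|^2\le\delta_\infty(u-u',w).
\end{equation}

Let $N<L$ be a non-trivial unipotent one-parameter subgroup, and let $w\in\fw$ be fixed by $N$. The function $1-\delta_\infty(\cdot,w)$ is continuous, positive definite and $N$-invariant, and equals $1$ at $0$. By Lemma~\ref{L:furst} it is the Fourier transform of a probability measure on the $N$-fixed functionals. Hence $\delta_\infty(nu-u,w)=0$ for $n\in N$ and $u\in\fr$. By \eqref{e:xi} the vector $\xi(u,w)$ is fixed by $N$, and by the Mautner phenomenon it is fixed by $L$. In view of (c), the sets $E_j(u,w)$ are then asymptotically $L$-invariant, so $\delta_\infty(u,w)\in\{0,1\}$. By continuity in $u$ we get $\delta_\infty(\cdot,w)=0$.

As $N$ varies, such vectors $w$ generate $\fw$ additively. By subadditivity $\delta_\infty=0$, contradicting $\Delta(\rho_j,r_j)=\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:unip}]
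By the theorem of Borel and Tits \cite{BT} there is a parabolic subalgebra $\fq$ which contains the normalizer of $\fr$, and whose unipotent radical contains $\fr$. Choose a Levi subalgebra of $\fq$ containing $\fl$. Its center contains a hyperbolic $Z\ne0$ such that the unipotent radical is the sum of the positive eigenspaces of $\ad Z$. The eigenspace of the largest eigenvalue is $\fl$-invariant and central in the unipotent radical. Let $\fw$ be an irreducible $\fl$-submodule of it. Apply Proposition~\ref{P:comm}, and then Lemma~\ref{L:dil}.
\end{proof}

\section{Proofs of the Rigidity Results}\label{S:proofs}

The preceding sections combine into a statement about general actions, in which no lattice appears.

\begin{thm}[Extension of cocycles]\label{T:ext}
Let $G$ be a connected semi-simple Lie group with finite center, whose action on $(X,\mu)$ satisfies {\rm(M1)} and {\rm(M2)}. Let $\fh$ be the Lie algebra of a large subgroup $H$. Then every lift $\sigma$ of $\fh$ extends to a unique lift $s$ of $\fg$. Every element of $\sA$ which preserves $\sigma$ preserves $s$.
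\end{thm}

\begin{proof}
It suffices to find $\fl\cong\mathfrak{sl}_2(\bR)$ in $\fh$ and a hyperbolic $Z_0\ne0$ in $\fg$, commuting with $\fl$, such that $\sigma|_\fl$ extends to $\fl\oplus\bR Z_0$. Indeed, Theorem~\ref{T:gl2} then extends $\sigma|_\fl$ to a lift $s$ of $\fg$. By Lemma~\ref{L:uniq}, applied to a diagonal element of $\fl$, the lift $s$ is unique and agrees with $\sigma$ on $\fh$. If $T$ preserves $\sigma$, then $Y\mapsto T^{-1}s(\bar TY)T$ is another extension, so it equals $s$.

Since $H^0$ is not amenable, $\fh$ contains a copy $\fl$ of $\mathfrak{sl}_2(\bR)$. The ideal $[\fh,\operatorname{rad}\fh]$ acts nilpotently in every finite dimensional representation of $\fh$, in particular on $\fg$. If this ideal is non-zero, apply Theorem~\ref{T:unip} to its center. Otherwise $\fh$ is the sum of its center and a semi-simple algebra $\fs$, and there are two cases.

Suppose that $\exp(\bR Z)$ is unbounded for some central $Z\in\fh$. By Corollary~\ref{C:hol}(2) the subalgebra $\fz(e^Z)$ has a lift in $C(\sigma(Z))$, and by Lemma~\ref{L:sep}(1) this lift extends $\sigma$. The hyperbolic and nilpotent Jordan components $Z_h$, $Z_n$ of $Z$ lie in $\fz(e^Z)$, commute with $\fl$, and are not both zero. If $Z_h\ne0$, take $Z_0=Z_h$. If not, apply Theorem~\ref{T:unip} with $\fr=\bR Z_n$.

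In the remaining case the center of $\fh$ and the compact ideals of $\fs$ generate a compact normal subgroup of $H^0$. As $H$ is large, $\fs$ has real rank at least two. Take for $\fl$ the $\mathfrak{sl}_2(\bR)$ of a restricted root of $\fs$, and take $Z_0\neq0$ in the kernel of that root.
\end{proof}

Note that in each case the proof exhibits a plane of commuting hyperbolic elements. So a group $G$ with a large subgroup has real rank at least two.

\medskip

We now pass to the dual action. Let $\Gamma$ be a lattice in a connected Lie group $G$, let $H<G$ be closed, and let $\alpha:\Gamma\times G/H\to\Lambda$ be a cocycle. Let $G$ act on $X=\Gamma\backslash G$ by $g:\Gamma x\mapsto\Gamma xg^{-1}$, and let $\Gamma$ act on $G\times\Lambda$ by
\[
 \gamma(x,\lambda)=(\gamma x,\;\alpha(\gamma,xH)\lambda).
\]
A Borel fundamental domain identifies the quotient with $X\times\Lambda$. It identifies $\sA$ with the group of maps $(x,\lambda)\mapsto(xg^{-1},b(x)\lambda)$ which commute with $\Gamma$. The formula
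\[
 \sigma_\alpha(h)(x,\lambda)=(xh^{-1},\lambda)
\]
defines a measurable, hence continuous, homomorphism $\sigma_\alpha:H\to\sA$. This is the usual bijection between cohomology classes over $\Gamma\acts G/H$ and over $H\acts X$. In particular $\sigma_\alpha$ defines a lift of $\fh$.

\begin{lem}[Duality]\label{L:dual}
Suppose that this lift of $\fh$ extends to a lift $s$ of $\fg$ which is preserved by $\sigma_\alpha(H)$. Then $\alpha$ is flat.
\end{lem}
\begin{proof}
Let $p:\tilde G\to G$ be the universal cover and $H'$ the identity component of $p^{-1}(H)$. The universal cover of $M=G/H$ is $\tilde M=\tilde G/H'$. Pulling back $s$, we get an action of $\tilde G$ on $\tilde G\times\Lambda$ of the form
\[
 k:(x,\lambda)\mapsto(xk^{-1},\,b(k,p(x))\lambda).
\]
A cocycle over the translation action of a group on itself is a coboundary. So there is a measurable $f:\tilde G\to\Lambda$ with invariant graph. If $f'$ is another such map, then $f^{-1}f'$ is translation invariant, hence constant. For $k\in H'$ we have $s(k)=\sigma_\alpha(p(k))$, that is, $b(k,\cdot)=e$. So $f$ descends to $\tilde M$.

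Each $\hat\gamma\in\hat\Gamma$ over $\gamma$ is induced by a map $x\mapsto\tilde\gamma x\tilde h^{-1}$ with $p(\tilde\gamma)=\gamma$ and $p(\tilde h)\in H$. The transformation
\[
 (x,\lambda)\mapsto(\tilde\gamma x\tilde h^{-1},\;\alpha(\gamma,p(x)H)\lambda)
\]
normalizes the $\tilde G$-action, because $\Gamma$ commutes with $s$ and $\sigma_\alpha(H)$ preserves $s$. It therefore maps the graph of $f$ to the graph of $f\cdot\rho(\hat\gamma)$, for a constant $\rho(\hat\gamma)\in\Lambda$. This is \eqref{e:flat}, and the cocycle identity shows that $\rho$ is a homomorphism.
\end{proof}

\subsection*{Proof of Theorem~\ref{T:A}}
The action on $\Gamma\backslash G$ satisfies (M1) and (M2), and $\sigma_\alpha(H)$ preserves the lift of $\fh$ which it defines. Apply Theorem~\ref{T:ext} and Lemma~\ref{L:dual}. \qed

\subsection*{Proof of Corollary~\ref{C:sharp}}
For $n\ge3$ the space $\bR^n\setminus\{0\}$ is simply connected, and the stabilizer $\SL_{n-1}(\bR)\ltimes\bR^{n-1}$ is large. If $Q$ is not minimal, then in (2) the group $H^0$ is non-amenable and has a non-trivial unipotent normal subgroup, so it is large. So is $\SO(p,q)$ for $q\ge2$. This gives all the positive statements.

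In the remaining cases $\hat\Gamma$ is finitely generated, so there are only finitely many classes of flat cocycles with values in $\bZ/2$. If $Q$ is minimal, then $H$ is amenable and the orbit relation on $G/H$ is hyperfinite \cite{Zimmer,CFW}. A properly ergodic hyperfinite relation has uncountably many classes of $\bZ/2$-valued cocycles. This proves (2).

Let $q=1$, let $P$ be the quadratic form of $H=\SO(n-1,1)$, and let $X$ be the space of unimodular lattices in $\bR^n$. A vector $v$ with $P(v)>0$ defines a hyperplane $v^\perp$ in the associated hyperbolic space, in which we fix a point $o$. For an interval $I\subset[1,2]$, $h\in H$ and $x\in X$, let $N_I(h,x)$ be the number of pairs $\pm v$ of primitive vectors of $x$ in the bounded set
\[
 \{v\in\bR^n: P(v)\in I,\ v^\perp\text{ separates }o\text{ from }h^{-1}o\}.
\]
Then $c_I=N_I\bmod2$ is a cocycle over $H\acts X$, additive in $I$. By the formulas of Siegel and Crofton, the mean of $N_I(h,\cdot)$ is $m=m(I)\cdot\operatorname{dist}(o,ho)$, where $m(I)$ is comparable to the length $|I|$. By Rogers' formula \cite{Rogers}, valid for $n\ge3$, its second moment is $m^2+m$. Hence
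\[
 m-m^2=\int N_I(2-N_I)\,d\mu\ \le\ \mu\{c_I(h,\cdot)\ne0\}\ \le\ m .
\]
Suppose that $c_{I_j}$ is the coboundary of $1_{E_j}$, where $0<|I_j|\to0$. By the upper bound the sets $E_j$ are asymptotically invariant. So $\mu(E_j)(1-\mu(E_j))\to0$ by (M2), and $\sup_h\mu(hE_j\sd E_j)\to0$. But choosing $h$ with $m=1/2$ makes the lower bound $1/4$. Thus $c_I$ is not a coboundary when $|I|>0$ is small. The cocycles $c_{[1,1+t]}$, for small $t>0$, are therefore pairwise non-cohomologous. \qed

\subsection*{Proof of Theorem~\ref{T:B}}
The deduction of (1) from superrigidity is standard, cf.\ \cite{PV,DV}. A stable orbit equivalence gives a countable-to-one nonsingular map $\theta:M\to Y$ which induces a bijection between orbits, modulo null sets. As $\Lambda$ acts freely, $\theta(\gamma y)=\alpha(\gamma,y)\theta(y)$ for a cocycle $\alpha$. With $f$ and $\rho$ as in \eqref{e:flat}, the map $\Theta(\tilde y)=f(\tilde y)^{-1}\theta(y)$ satisfies
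\[
 \Theta(\hat\gamma\tilde y)=\rho(\hat\gamma)\Theta(\tilde y).
\]
If $\Theta(\tilde y')=\lambda\Theta(\tilde y)$, then $\tilde y'=\hat\gamma\tilde y$ for some $\hat\gamma$, and $\lambda=\rho(\hat\gamma)$ by freeness. So the fibers of $\Theta$ are the orbits of $N=\ker\rho$, which therefore admit a measurable transversal. For the same reason $Y$ is induced from the action of $\rho(\hat\Gamma)$ on $\Theta(\tilde M)\cong\tilde M/N$. This proves (1).

By Margulis' normal subgroup theorem \cite{Margulis}, the image of $N$ in $\Gamma$ is central in $G$ or has finite index. Suppose that $\pi_1(M)$ is finite. In the second case $N$ has finite index in the ergodic group $\hat\Gamma$, so it has finitely many ergodic components in $\tilde M$. Since $\dim M>0$, this contradicts the existence of a transversal. Parts (2) and (3) follow. \qed

\subsection*{Proof of Theorem~\ref{T:C}}
The kernel of the $G$-action on $G/H$ is a proper normal subgroup, so it meets $\Gamma$ trivially. The fixed point set of each $\gamma\neq e$ is thus a proper analytic subset. Hence $\Gamma\cap gHg^{-1}=\{e\}$ for a.e.\ $g$, and both $\Gamma\acts G/H$ and $H\acts\Gamma\backslash G$ are essentially free.

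Brothier, Deprez and Vaes \cite[Theorem A]{BDV} proved that the crossed product by an essentially free, probability measure preserving action of a product of connected rank one simple Lie groups with finite center has a unique Cartan subalgebra, up to unitary conjugacy. This applies to the ${\rm II}_\infty$ factor
\[
 L^\infty(\Gamma\backslash G)\rtimes H\ \cong\ L^\infty(G)\rtimes(\Gamma\times H)\ \cong\ (L^\infty(G/H)\rtimes\Gamma)\,\bar\otimes\,B(\ell^2).
\]
If this factor is also isomorphic to $(L^\infty(Y)\rtimes\Lambda)\,\bar\otimes\,B(\ell^2)$, then $L^\infty(Y)\,\bar\otimes\,\ell^\infty$ and $L^\infty(G/H)\,\bar\otimes\,\ell^\infty$ are conjugate. By \cite{FM} the actions are stably orbit equivalent, and Theorem~\ref{T:B} applies. \qed

\subsection*{Proof of Theorem~\ref{T:D}}
Recall that superrigidity depends only on the action of the group of lifts on the universal cover. So in (1) we may consider $\Delta\ltimes\bZ^n$ acting on $\bR^n=(S\ltimes\bR^n)/S$. In (2) we may consider $\Delta\times\Gamma$ acting on $G=(S\times G)/S$, with $S$ embedded diagonally.

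In both cases a lattice $\Gamma'$ in a connected Lie group $G'$ acts on $G'/S$, and $S$ is ergodic on $X=\Gamma'\backslash G'$. Ergodicity follows from Borel's density theorem in (1), and from the Howe--Moore theorem in (2). So the $S$-action satisfies (M1) and (M2). The Lie algebra $\fs$ of $S$ contains a subalgebra $\fl\oplus\bR Z_0$ as in Theorem~\ref{T:gl2}. By that theorem and Lemma~\ref{L:uniq}, every lift of $\fs$ extends to the Lie algebra of $G'$. Since $S$ is connected, Lemma~\ref{L:dual} applies.

In (3) we may consider $\Gamma\acts G/\Delta$. Given $\alpha$, put $\sigma=\sigma_\alpha$. We need a lift of $\fg$ preserved by $\sigma(\Delta)$. Let $a\in\Delta_2$ have infinite order. By Corollary~\ref{C:hol}(2), $\fz(a)$ has a lift in $C(\sigma(a))$. This lift is unique, so it is preserved by $\sigma(\Delta_1)$. The centralizer of $a$ in $G$ has finitely many components and contains $\Delta_1$. Its identity component is thus non-amenable, with non-compact center, so the centralizer is large. Theorem~\ref{T:ext} gives a lift $s$ of $\fg$ preserved by $\sigma(\Delta_1)$.

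For $h\in\Delta_2$ the lift $s'(Y)=\sigma(h)^{-1}s(hY)\sigma(h)$ is also preserved by $\sigma(\Delta_1)$. For some $b\in\Delta_1$, $\Ad b$ has an eigenvalue of modulus different from $1$. Otherwise $\Delta_1$ would have bounded traces, hence bounded image, on each irreducible subquotient of the complexification of $\fg$, and being discrete it would be amenable. On $\fu(b^{\pm1})$ both $s$ and $s'$ take values in $\con(\sigma(b)^{\pm1})$, so they agree. These two subalgebras generate a non-zero ideal of $\fg$, which contains a non-zero hyperbolic element. By Lemma~\ref{L:uniq}, $s'=s$. So $\sigma(\Delta)$ preserves $s$, and $\alpha$ is flat by Lemma~\ref{L:dual}.

Finally, the proof of Theorem~\ref{T:B}(1) used only ergodicity and superrigidity. \qed

\begin{thebibliography}{99}

\bibitem{BFGW} U.~Bader, A.~Furman, A.~Gorodnik, B.~Weiss, \emph{Rigidity of group actions on homogeneous spaces, III}, Duke Math. J. \textbf{164} (2015).

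\bibitem{BLR} M.~Blum, M.~Luby, R.~Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993).

\bibitem{BT} A.~Borel, J.~Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs, I}, Invent. Math. \textbf{12} (1971).

\bibitem{BDV} A.~Brothier, T.~Deprez, S.~Vaes, \emph{Rigidity for von Neumann algebras given by locally compact groups and their crossed products}, Comm. Math. Phys. \textbf{361} (2018); arXiv:1703.09092.

\bibitem{Burger} M.~Burger, \emph{Kazhdan constants for $\SL(3,\bZ)$}, J. Reine Angew. Math. \textbf{413} (1991).

\bibitem{CFW} A.~Connes, J.~Feldman, B.~Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems \textbf{1} (1981).

\bibitem{CT} Y.~Cornulier, R.~Tessera, \emph{A characterization of relative Kazhdan property T for semidirect products with abelian groups}, Ergodic Theory Dynam. Systems \textbf{31} (2011).

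\bibitem{Cowling} M.~Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. \textbf{739}, Springer, 1979.

\bibitem{DK} D.~Damjanovi\'c, A.~Katok, \emph{Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\bR^k$ actions}, Discrete Contin. Dyn. Syst. \textbf{13} (2005).

\bibitem{DV} D.~Drimbe, S.~Vaes, \emph{Superrigidity for dense subgroups of Lie groups and their actions on homogeneous spaces}, Math. Ann. \textbf{386} (2023); arXiv:2107.06159.

\bibitem{FM} J.~Feldman, C.~C.~Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras, II}, Trans. Amer. Math. Soc. \textbf{234} (1977).

\bibitem{F99} A.~Furman, \emph{Orbit equivalence rigidity}, Ann. of Math. \textbf{150} (1999).

\bibitem{F07} A.~Furman, \emph{On Popa's cocycle superrigidity theorem}, Int. Math. Res. Not. (2007); arXiv:math/0608364.

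\bibitem{F08} A.~Furman, \emph{Measurable rigidity of actions on infinite measure homogeneous spaces, II}, J. Amer. Math. Soc. \textbf{21} (2008); arXiv:math/0605273.

\bibitem{F11} A.~Furman, \emph{A survey of measured group theory}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem{GITD} D.~Gaboriau, A.~Ioana, R.~Tucker-Drob, \emph{Cocycle superrigidity for translation actions of product groups}, Amer. J. Math. \textbf{141} (2019); arXiv:1603.07616.

\bibitem{Io11} A.~Ioana, \emph{Cocycle superrigidity for profinite actions of property (T) groups}, Duke Math. J. \textbf{157} (2011).

\bibitem{Io17} A.~Ioana, \emph{Strong ergodicity, property (T), and orbit equivalence rigidity for translation actions}, J. Reine Angew. Math. \textbf{733} (2017).

\bibitem{Jol} P.~Jolissaint, \emph{On property (T) for pairs of topological groups}, Enseign. Math. \textbf{51} (2005).

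\bibitem{KaSp} A.~Katok, R.~Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES \textbf{79} (1994).

\bibitem{KS} D.~Kelmer, P.~Sarnak, \emph{Strong spectral gaps for compact quotients of products of ${\rm PSL}(2,\bR)$}, J. Eur. Math. Soc. \textbf{11} (2009).

\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Po07} S.~Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. \textbf{170} (2007).

\bibitem{Po08} S.~Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem{PV} S.~Popa, S.~Vaes, \emph{Cocycle and orbit superrigidity for lattices in $\SL(n,\bR)$ acting on homogeneous spaces}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011; arXiv:0810.3630.

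\bibitem{Rogers} C.~A.~Rogers, \emph{Mean values over the space of lattices}, Acta Math. \textbf{94} (1955).

\bibitem{ShSt} Y.~Shalom, T.~Steger, \emph{Measurable rigidity of actions on infinite measure homogeneous spaces}, unpublished; see \cite{F08}.

\bibitem{Zimmer} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
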